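# Lefschetz pencils and the Hochschild cohomology of Fukaya categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We close up each thimble of a Lefschetz pencil to a Lagrangian sphere with one double point. With these spheres as objects, the Hochschild cohomology of the relative Fukaya category becomes quantum cohomology once the Novikov parameter is inverted. This holds in dimension at least three, for every projective Calabi-Yau manifold and every Fano manifold with an anticanonical Lefschetz pencil. In the Fano case, we also identify the Fukaya category with the singularity categories of the fibres of a noncommutative family.

## 1. Introduction

This paper extracts from a Lefschetz pencil a finite collection of closed immersed Lagrangian spheres whose Floer theory determines quantum cohomology. For anticanonical pencils, the same spheres give a geometric meaning to the fibres of the associated noncommutative family.

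**(1a) The closed-open map.** Let $M$ be a connected smooth complex projective variety of dimension $n\geq 3$. Let $D$ be a smooth member of a Lefschetz pencil of ample hypersurfaces, and give $M$ the symplectic class $[D]$. We assume that
$$K_M^{-1}\cong \mathcal O(ND),\qquad N\in\{0,1\}.\tag{1.1}$$
The case $N=0$ covers all varieties with trivial canonical bundle. The case $N=1$ is that of anticanonical pencils, as in [S3].

The relative Fukaya category $\mathcal F(M,D)$ has closed exact Lagrangian submanifolds of $M\setminus D$ as objects, and counts polygons $u$ in $M$ with weight $q^{u\cdot D}$. It is a curved $A_\infty$-category over the graded ring $\mathbb K=\mathbb C[[q]]$, where $|q|=2N$. It comes with a ring homomorphism
$$CO: QH^*(M)=H^*(M)\otimes\mathbb K\longrightarrow HH^*(\mathcal F(M,D)).\tag{1.2}$$

Kontsevich [K] proposed that quantum cohomology is the Hochschild cohomology of the Fukaya category, and Seidel [S1] proposed to approach such questions through $\mathcal F(M,D)$. The available criteria [AFOOO, G2, GPeS] start from a sufficiently large supply of Lagrangian submanifolds. That supply has been found case by case, for instance for hypersurfaces [Sh1, Sh2].

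We give a uniform construction, at the price of allowing one double point. Each thimble $L_i$ of the pencil determines an exact immersed sphere $S_i$ in $M\setminus D$. If $N=1$, its double point has degree one and can be given a weight $b\in\mathbb C$. We call the resulting objects *Whitney branes*. From now on, the objects of $\mathcal F(M,D)$ are the Whitney branes together with any collection of closed embedded exact graded Spin Lagrangian submanifolds.

**Theorem 1.1.** *The map (1.2) becomes an isomorphism after inverting $q$. So does the open-closed map, defined on $q$-adically completed Hochschild homology.*

If $N=0$, the spheres form an uncurved $A_\infty$-algebra of finite rank over $\mathbb C[[q]]$. That algebra therefore determines the quantum cohomology ring over $\mathbb C((q))$, with no assumption about a mirror or about embedded Lagrangian submanifolds.

**Remark 1.2.** The order of operations matters: Hochschild cohomology is formed over $\mathbb K$, and $q$ is inverted afterwards. We do not prove the stronger assertion in which $q$ is first inverted in the category. In particular, we do not show that the Fukaya category over the Novikov field is nonzero.

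**(1b) The fibres of the pencil.** Now take $N=1$. The construction in [S3] belongs to a conjectural picture [S2, Section 1c] which relates a noncommutative pencil to the wrapped category of $M\setminus D$ and its deformation. The introduction of [S3] suggests defining the fibres away from $\infty$ through that wrapped category, and leaves their geometric nature open.

Pomerleano and Seidel [PS1] carried out such a definition. The wrapped Floer algebra $R$ of the thimbles is linear over $\mathbb C[t]$, where $t$ acts by the Borman-Sheridan class, and one sets
$$F_\lambda=R\otimes^{L}_{\mathbb C[t]}\mathbb C[t]/(t-\lambda).$$
We use these fibres, and do not compare them with the popsicle definition in [S3].

Let $\mathcal F(M,D)_\lambda$ be the split-closure of the category of twisted complexes with bounding cochains whose curvature is $\lambda q$ times the identity. Let $D^{\mathrm{fd}}(F_\lambda)$ be the derived category of modules with finite-dimensional cohomology.

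**Theorem 1.3.** *For each $\lambda\in\mathbb C$, the following hold.*

*(i) With suitable weights, the $S_i$ are objects of $\mathcal F(M,D)_\lambda$, and their endomorphism algebra is quasi-isomorphic to $F_\lambda$.*

*(ii) This extends to an equivalence $\mathcal F(M,D)_\lambda\simeq D^{\mathrm{fd}}(F_\lambda)$. Up to split-closure, it induces*
$$\mathcal F(M,D)_\lambda\otimes_{\mathbb K}\mathbb K[q^{-1}]\simeq D^{\mathrm{fd}}(F_\lambda)/\mathrm{Perf}(F_\lambda).$$

*(iii) The ring $HH^*(\mathcal F(M,D)_\lambda)[q^{-1}]$ is the generalized eigenspace of quantum multiplication by $c_1(M)$, for the eigenvalue $\lambda q$.*

Thus, the monotone Fukaya category formed by these objects is the singularity category of $F_\lambda$. Every object of the singularity category is represented, up to summands, by a twisted complex of closed Lagrangian spheres.

**(1c) Sources of the argument.** The new geometric step is to identify Whitney branes with cones of the Borman-Sheridan class. It is related to the handle attachment triangle of [GPS2]. Weighted double points come from immersed Floer theory [AJ], and were used for Whitney spheres in [DET].

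The passage from smoothness to injectivity of the open-closed map follows Shklyarov [Shk] and Ganatra [G2]. Here it has to be adapted to a pair of categories, of which one is smooth and the other proper. For $N=1$, we rely on the computation of deformed symplectic cohomology in [PS1, PS2].

**(1d) Content of the paper.** Section 2 contains the algebra. Section 3 states the Floer-theoretic results that we use, and two properties of the Borman-Sheridan class. Section 4 constructs the Whitney branes and locates them in the wrapped category. Section 5 proves the theorems.

## 2. Background: algebra

**(2a) Deformations.** The ground field is $\mathbb C$. All gradings are cohomological, and $V[[q]]$ is completed degree by degree. A deformation $\mathcal A_q$ of an $A_\infty$-category $\mathcal A$ is a curved $A_\infty$-structure on $\mathcal A[[q]]$ reducing to the given one. Functors between deformations may have a term of arity zero, divisible by $q$. Hochschild complexes and tensor products are taken over $\mathbb K$ and completed.

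A $\mathbb K$-linear chain map between complexes of the form $V[[q]]$ is a quasi-isomorphism if it is one modulo $q$. Hence Morita invariance and the Künneth formula carry over to deformations, and quasi-isomorphic functors induce the same map on Hochschild homology.

The Kodaira-Spencer class is $z=[\partial_q\mu]\in HH^{2-2N}(\mathcal A_q)$. Its reduction modulo $q$ is the *first order class*. Maurer-Cartan theory gives the following.

**(2.1)** If $\mathcal B\subset\mathcal A$ is full and $HH^*(\mathcal A)\to HH^*(\mathcal B)$ is an isomorphism, then restriction is a bijection on isomorphism classes of deformations, and preserves their Hochschild cohomology.

**(2.2)** If $N=1$ and $HH^{<0}(\mathcal A)=0$, then deformations with the same first order class are isomorphic. Indeed, the discrepancy at order $q^j$ lies in $HH^{2-2j}(\mathcal A)$.

**(2b) Finite-dimensional modules.** Let $R$ be a homologically smooth dg algebra, and $\mathcal W$ the dg category of cofibrant perfect right modules. Let $\mathcal P\subset\mathcal W$ consist of those with finite-dimensional cohomology. By smoothness, every module with finite-dimensional cohomology is perfect.

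Fix $w\in HH^{2-2N}(R)$. Let $\Sigma$ be the set of powers of $w$ if $N=0$, and the set of nonzero polynomials in $w$ if $N=1$. For the rest of this section, we assume:

**(2.3)** $HH^{<0}(R)=0$, and $HH_*(R)$ is bounded below. If $N=0$, then $HH_*(R)$ is finite-dimensional in each degree, and the cone of $w$ on $R$ lies in $\mathcal P$. If $N=1$, then $H^*(R)$ is finitely generated over $\mathbb C[w]$.

Suppose that $N=1$. Since the diagonal bimodule is perfect, $HH^*(R)$ and $HH_*(R)$ are also finitely generated over $\mathbb C[w]$. The connective cover of the $E_2$-algebra of Hochschild cochains is the commutative ring $HH^0(R)$. Therefore $w$ gives $\mathcal W$ a $\mathbb C[t]$-linear structure [L, Section 5.3], and we may take $R$ to be a cofibrant dg algebra over $\mathbb C[t]$, with $t$ representing $w$. Adding the curvature term $qt$ defines the *standard deformation* of $\mathcal W$.

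**Lemma 2.1.** *(i) The cones of the elements of $\Sigma$, acting on $R$, split-generate $\mathcal P$.*

*(ii) The relative Hochschild homology of $\mathcal P\subset\mathcal W$ is $\Sigma^{-1}HH_*(R)$.*

*(iii) $HH^{<0}(\mathcal P)=0$. If $N=0$, the restriction map $HH^*(\mathcal W)\to HH^*(\mathcal P)$ is an isomorphism.*

*Proof.* The cones lie in $\mathcal P$ by (2.3). Conversely, any $P\in\mathcal P$ has a finite-dimensional graded endomorphism algebra, so some $f\in\Sigma$ vanishes on it. Then $P$ is a summand of the cone of $f$ on $P$. That cone is split-generated by the cone of $f$ on $R$, which proves (i).

Let $\Gamma$ be the fibre of the bimodule map $R\to\Sigma^{-1}R$. By (i), tensoring with $\Gamma$ is the projection to the localizing subcategory generated by $\mathcal P$. Hence
$$HH_*(\mathcal P)\cong HH_*(R,\Gamma),\qquad HH^*(\mathcal P)\cong \mathrm{Ext}^*_{R^{op}\otimes R}(\Gamma,R).$$
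The first formula gives (ii). The second expresses the Hochschild cochain complex of $\mathcal P$ as the derived $\Sigma$-adic completion of that of $R$. If $N=0$, completion changes nothing, because $|w|=2$ and $HH^*(R)$ is bounded below. If $N=1$, finite generation shows that $HH^j(\mathcal P)$ is the product over $\lambda$ of the $(w-\lambda)$-adic completions of $HH^j(R)$. ∎

**(2c) The Mukai pairing.** Morphism spaces in $\mathcal P$ have finite-dimensional cohomology. For any deformation $\mathcal P_q$, the hom functor and the supertrace therefore define the Mukai pairing
$$\langle\cdot,\cdot\rangle: HH_*(\mathcal P_q)\otimes HH_*(\mathcal P_q)\longrightarrow\mathbb K.$$
Here one identifies the Hochschild homology of a category with that of its opposite. The pairing is preserved by functors which are cohomologically full and faithful modulo $q$.

**Proposition 2.2.** *Let $\mathcal W_q$ be a deformation with first order class $w$, and $\mathcal P_q$ its restriction. If $N=0$, assume that $qz$ is nilpotent. If $N=1$, assume that $HH_*(\mathcal W_q)[q^{-1}]$ has finite rank. Then:*

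*(i) The kernel and cokernel of $\iota:HH_*(\mathcal P_q)\to HH_*(\mathcal W_q)$ are annihilated by a power of $q$.*

*(ii) The $q$-torsion in $HH_*(\mathcal P_q)$ has bounded exponent (degree by degree, if $N=0$).*

*(iii) The Mukai pairing on $HH_*(\mathcal P_q)[q^{-1}]$ is nondegenerate.*

*Proof.* (i) Let $H_{\mathrm{rel}}$ be the relative term in the long exact sequence of $\iota$. The ring $HH^*(\mathcal W_q)$ acts on that sequence by cap product. For $f(w)\in\Sigma$, the class $f(z)$ acts invertibly on $H_{\mathrm{rel}}$, since it does so modulo $q$ by Lemma 2.1(ii). If $N=0$, nilpotence of $qz$ gives the result.

If $N=1$, the groups $HH_*(R)$ and $HH_*(\mathcal P)$ live in bounded degrees. The $q$-adic spectral sequences therefore have finitely many terms in each total degree. They show that $HH_*(\mathcal W_q)$ is finitely generated over $\mathbb C[z,q]$, and that $HH_*(\mathcal P_q)$ is a torsion $\mathbb C[z]$-module. Hence
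$$H_{\mathrm{rel}}\cong HH_*(\mathcal W_q)\otimes_{\mathbb C[z]}\mathbb C(z).$$
This is finitely generated over $\mathbb C(z)[q]$. By the finite rank assumption, it vanishes when $q$ is inverted. So a power of $q$ annihilates it.

(ii) The corresponding statement for $\mathcal W_q$ follows from finite generation: over $\mathbb C[z,q]$ if $N=1$, and over $\mathbb K$ in each degree if $N=0$. Now apply (i).

(iii) We may assume that the deformation comes from a curved dg algebra $R_q$. Indeed, if $R$ is cofibrant over $\mathbb C$, its Hochschild dg Lie algebra is quasi-isomorphic to the subalgebra $R[1]\oplus\mathrm{Der}(R)$. As a model for $\mathcal W_q$, take the curved dg category of modules $P[[q]]$, for $P\in\mathcal W$, equipped with an arbitrary lift of the differential satisfying the Leibniz rule. Let $\mathcal E_q$ be the analogous category of bimodules.

The Mukai pairing extends to $HH_*(\mathcal W_q^{op})\otimes HH_*(\mathcal P_q)$, because morphisms from a perfect module to an object of $\mathcal P$ have finite-dimensional cohomology. On the first factor, $\mathcal W_q$ can be replaced by the single object $R_q$.

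Let $B$ be the bar resolution of $R_q$, with curvature insertions included in its differential. By smoothness of $R$, it is an object of $\mathcal E_q$. It has zero curvature, so its identity defines a Hochschild class. After inverting $q$, the Künneth formula writes that class as a finite sum
$$\sum_j\alpha'_j\otimes\alpha_j,\qquad \alpha'_j\in HH_*(R_q^{op})[q^{-1}],\quad \alpha_j\in HH_*(R_q)[q^{-1}].$$
To see that the sum is finite, transfer the Hochschild differential to $HH_*(R)[[q]]$. By (2.3), the tensor square of that complex needs no completion.

Consider the functor $\mathcal P_q\otimes\mathcal E_q\to\mathcal W_q$, $(P,E)\mapsto P\otimes_{R_q}E$. For the free bimodule $E$, it gives $\mathrm{hom}(R_q,P)\otimes_{\mathbb K}R_q$. The induced map on Hochschild homology is therefore $\beta\otimes\alpha'\otimes\alpha\mapsto\pm\langle\alpha',\beta\rangle\alpha$. For $E=B$, the functor is quasi-isomorphic to the inclusion. Consequently,
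$$\iota(\beta)=\sum_j\pm\langle\alpha'_j,\beta\rangle\,\alpha_j.$$
After inverting $q$, part (i) says that $\iota$ is injective and that every $\alpha'_j$ comes from $\mathcal P_q^{op}$. Hence each nonzero $\beta$ pairs nontrivially with some class. ∎

**(2d) Modules over a fibre.** Take $N=1$ and the standard deformation. Its objects with bounding cochain and curvature $\lambda q$ are pairs $\mathbf P=(P,h)$, where $P\in\mathcal P$ and
$$h\in q\,\mathrm{hom}_R(P,P)[[q]],\qquad |h|=1,\qquad (d+h)^2=q(\lambda-t).$$
They form a dg category $\mathcal M_\lambda$ over $\mathbb K$. Represent $F_\lambda$ by $K=R[\epsilon]$, where $|\epsilon|=-1$ and $d\epsilon=\lambda-t$. Each $P\in\mathcal W$ gives an object $P\otimes_RK$ of $\mathcal M_\lambda$, with $h=q\epsilon$.

The following is a form of the familiar relation between matrix factorizations and singularity categories [O, Pr].

**Lemma 2.3.** *The functor $\Phi=\mathrm{hom}(K,\cdot)$ is an equivalence $\mathcal M_\lambda\to D^{\mathrm{fd}}(F_\lambda)$. Under it, inverting $q$ corresponds to taking the quotient by perfect modules.*

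*Proof.* Restricting to $P\otimes1$ and setting $q=0$ gives a quasi-isomorphism
$$\mathrm{hom}(P\otimes_RK,\mathbf P')\longrightarrow\mathrm{hom}_R(P,P').\tag{2.4}$$
Indeed, the kernel has two summands, and the term $q\epsilon$ in the differential maps one isomorphically to the other. In particular, $K$ has endomorphism algebra $F_\lambda$, and $\Phi(\mathbf P')$ has the same cohomology as $P'$. It follows that $\Phi$ is a quasi-isomorphism on morphisms whose source is split-generated by $K$.

Given $\mathbf P$, let $Z_k$ be the fibre of $q^k:\mathbf P\to\mathbf P[2k]$. Then
$$\mathrm{hom}(Z_k,\mathbf P')\simeq\mathrm{hom}(\mathbf P,\mathbf P')/q^k.$$
Comparison with (2.4) gives $Z_1\simeq P\otimes_RK$, so every $Z_k$ is split-generated by $K$. By completeness, $\mathrm{hom}(\mathbf P,\mathbf P')$ is the homotopy limit of the $\mathrm{hom}(Z_k,\mathbf P')$. Since $\Phi(\mathbf P)$ has bounded cohomology, it is the homotopy colimit of the $\Phi(Z_k)$. Hence $\Phi$ is cohomologically full and faithful.

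A cofibrant $K$-module $P$ with finite-dimensional cohomology is perfect over $R$. It defines an object $(P,q\epsilon)$, and the natural $K$-linear map $P\to\Phi(P,q\epsilon)$ is a quasi-isomorphism by (2.4). This proves essential surjectivity.

Finally, the cone of $q$ on any object is perfect, and $q$ acts nilpotently on morphisms out of a perfect module. These two facts give the last assertion. ∎

## 3. Background: geometry

**(3a) The complement of the divisor.** Remove a small standard neighbourhood of $D$. The outcome is a Liouville domain $X$, which is Weinstein up to deformation. On a collar $r_0\leq r\leq r_3$, its Liouville form is $\theta=r\alpha$, where $\alpha$ is a connection on the circle bundle $\partial X\to D$. The Reeb flow $\phi_s$ is a free action of $\mathbb R/\mathbb Z$. We grade Lagrangian submanifolds using a volume form with a pole of order $N$ along $D$. A full turn of the Reeb flow then acts on gradings as the shift $[2-2N]$.

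The thimbles $L_1,\dots,L_m$ are Lagrangian discs, which we take to be conical on the collar. The boundary $\Lambda_i$ of $L_i$ is a horizontal lift of the vanishing cycle $V_i\subset D$ (compare [S3, Section 7]). We assume that the $V_i$ are pairwise transverse.

Fix one thimble and drop its index. Since $V$ is embedded, the Reeb flow embeds $\mathbb R/\mathbb Z\times\Lambda$ into $\partial X$. A path $\gamma$ in the $(r,s)$-annulus therefore defines a Lagrangian submanifold $\gamma\times\Lambda$, on which $\theta=r\,ds$. The thimble itself corresponds to $s=0$.

Choose $r_0<r_1<r_2<r_3$. For non-integral $\sigma>0$, define the wrapped thimble $L^\sigma$ as follows. First push $L$ off itself by a small Hamiltonian which equals $\varepsilon r$ on the collar and has a single critical point on $L$. Then let $s$ increase from $\varepsilon$ to $\sigma$ over $[r_0,r_1]$, and remain constant afterwards. Each integer passed by $s$ adds a copy of $\Lambda=S^{n-1}$ to $L^\sigma\cap L$. After a Morse perturbation, we get:

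**(3.1)** $CF^*(L^\sigma,L)$ has a generator $x$ of degree $0$, which represents the identity in $HW^0(L,L)$. For each integer $0<k<\sigma$, it has two more generators, of degrees $k(2-2N)$ and $k(2-2N)+n-1$. We write $y$ for the first of these when $k=1$.

Since $n\geq3$, the differential vanishes for $\sigma<2$. If $N=1$, it vanishes for all $\sigma$, and $HW^0(L,L)$ is infinite-dimensional.

We use the following results on wrapped Floer theory.

**(3.2)** The thimbles generate the wrapped category of $X$ [CDGG, GPS2]. Their endomorphism algebra $R$ is smooth, and the maps $HH_{*-n}(R)\to SH^*(X)\to HH^*(R)$ are isomorphisms [CDGG, G1]. In particular, the thimbles satisfy the hypothesis of Abouzaid's split-generation criterion [A].

The Morse-Bott spectral sequence for $SH^*(X)$ starts with $H^*(X)$ and the groups $H^{*-k(2-2N)}(\partial X)$, for $k\geq1$. Hence $SH^{<0}(X)=0$. For $N=0$, it also shows that $SH^*(X)$ is finite-dimensional in each degree.

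Take a Hamiltonian $H$ on $M$ which vanishes on $X$, depends only on $r$ outside it, and has slope $\sigma\in(1,2)$ near $D$. The *Borman-Sheridan class* in $SH^{2-2N}(X)$ counts Floer planes for $H$ which meet $D$ only at the origin, with multiplicity one, and whose limit lies outside $D$ [T, GP, PS2]. We write $w$ for this class and for its image in $HH^*(R)$.

**(3.3)** If $N=1$, then $H^*(R)$ is finitely generated over $\mathbb C[w]$. Moreover, the wrapped category has a deformation with first order class $w$ whose Hochschild homology, after inverting $q$, is isomorphic to $H^{*+n}(M)[q^{\pm1}]$ [PS1, PS2]. (See [PS1, Section 1.3] for a summary; we only need the non-equivariant statement.)

**(3b) The relative Fukaya category.** The category $\mathcal F(M,D)$ is a deformation of the Fukaya category of closed exact Lagrangian submanifolds in $X$. We need three of its properties, formulated in [GPeS] and established in [PeS1, PeS2, GS]. They come from $\mathbb K$-linear chain maps and homotopies, so they apply to completed Hochschild complexes.

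**(3.4)** $CO$ is a unital ring homomorphism, and $CO([D])=qz$. The open-closed map $OC:HH_*(\mathcal F(M,D))\to QH^{*+n}(M)$ is a map of $QH^*(M)$-modules.

**(3.5)** Up to a shift by $n$, the Hochschild cochain complex is quasi-isomorphic to the $\mathbb K$-linear dual of the Hochschild chain complex. Under this identification and Poincaré duality, $CO$ is dual to $OC$.

**(3.6)** Up to sign, $OC$ takes the Mukai pairing to the intersection pairing on $M$.

**(3c) Two properties of the Borman-Sheridan class.** The first extends the gluing argument of [T] from discs to polygons; see [R] for related work. We fix the sign of $w$ to suit it. That does not affect (3.3), since one can replace $q$ by $-q$.

**Lemma 3.1.** *The first order class of $\mathcal F(M,D)$ is the restriction of $w$.*

*Proof.* The first order term counts polygons which have intersection number one with $D$, with an interior marked point $p$ mapped to $D$. Switch on the inhomogeneous term given by $H$ around $p$, as in the closed-open map of $X$, and stretch a neck there. This does not change the limits at the boundary punctures, since $H$ vanishes on $X$. Intersections with $D$ remain positive, since the flow of $H$ preserves $D$.

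Breaking along an orbit outside $D$ gives a plane contributing to $w$, together with a polygon disjoint from $D$ contributing to the closed-open map. The parametrized moduli spaces therefore give the required Hochschild coboundary, once two other kinds of limit are excluded.

First, an orbit could lie in $D$. Compactify each end asymptotic to such an orbit by adding a point. For a component not contained in $D$, the Fourier expansion of the normal part bounds the intersection multiplicity at that point. It is at least $\lfloor\sigma\rfloor+1=2$ at an input, and at least $-\lfloor\sigma\rfloor=-1$ at an output (see [PS2], or [S3, Section 7b] for strips). A component inside $D$ has nonnegative intersection number, equal to its area.

Proceeding outwards from $p$, it follows inductively that the part of the broken curve inside a given orbit has intersection number at least $0$ if that orbit lies in $D$, and at least $1$ otherwise. The component following the last orbit in $D$ adds at least $2$. This exceeds the total of one.

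Second, a sphere could bubble off. It would use up the entire intersection number. Hence it is simple, and the remaining curve is disjoint from $D$, so the sphere is not contained in $D$. Such configurations have codimension at least two. ∎

Write $w_L\in HW^{2-2N}(L,L)$ for the value of $w$ on $L$.

**Lemma 3.2.** *The class $w_L$ comes from $HF^{2-2N}(L^\sigma,L)$, with $\sigma\in(1,2)$, and its coefficient of $y$ is nonzero.*

*Proof.* The first statement holds because $H$ has slope $\sigma$. If $N=1$ and the coefficient vanished, $w_L$ would be a scalar. By (3.3), $HW^*(L,L)$ would then be finite-dimensional, which it is not.

For $N=0$, we use a low energy argument as in [GP]. Support $H$ in a disc bundle over $D$ whose fibres have area $\eta$. By action considerations, the coefficient of $y$ involves only planes asymptotic to simple Reeb orbits, followed by closed-open discs from those orbits to $y$. Both have energy $O(\eta)$. For small $\eta$, the monotonicity lemma confines these configurations to a neighbourhood of $V$ in $M$.

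That neighbourhood is the product of a disc and a neighbourhood of the zero-section in $T^*V$. The function $H$ depends only on the first factor, and $L$ is the product of a radius and $V$. Use split Floer data, with a small Morse perturbation on the second factor. That factor contributes the unit of $H^*(V)$. The first factor is the same low energy problem as for $S^2$ relative to two points. In that case, $w\in SH^*(T^*S^1)$ is the sum of the two simple orbits, and the closed-open map takes these to the two shortest nonconstant chords of a cotangent fibre. Hence the coefficient is $\pm1$. ∎

## 4. Whitney spheres

**(4a) Construction.** Take a small $\delta>0$. Near $r=r_2$, the discs $L$ and $L^{1-\delta}$ correspond to the paths $s=0$ and $s=-\delta$. Cut both off at $r=r_2$. Join the two paths by an arc in $\{r\geq r_2,\ -\delta\leq s\leq0\}$ along which $s$ is monotone, and call the product of this arc with $\Lambda$ the *cap*.

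The two discs and the cap form an immersed Lagrangian sphere $S\subset X$. Its only double point is $x\in L^{1-\delta}\cap L$. Being a sphere, $S$ is exact, gradable and Spin.

Grade $S$ so that it agrees with $L$ on the first disc. Passing from $L$ through the cap turns the tangent direction in the $(r,s)$-plane by $-\pi$, which is the shift $[1]$. At its boundary, $L^{1-\delta}$ is already shifted by $[2-2N]$ relative to $L$. The second disc therefore carries the grading of $L^{1-\delta}[2N-1]$. We regard $x$ as a jump from the second disc to the first. It has degree
$$|x|=2N-1.$$

Its action $c$ is the integral of $\theta$ along a path in $S$ which starts at $x$ on the second disc and ends at $x$ on the first. Along that path $s$ increases by $1-\varepsilon$, and the part outside the collar contributes $O(\varepsilon)$. Hence $c>0$.

**(4b) Floer theory.** A *teardrop* is a nonconstant pseudo-holomorphic disc in $X$ whose boundary lifts to the sphere except at one point. Its area must be $c$, and its expected dimension modulo reparametrization is $|x|-2<0$. Teardrops are discs with one positive puncture for the Legendrian lift of $S$. Such discs are regular after a generic perturbation of the almost complex structure near the double point [EES]. We can therefore fix an almost complex structure $J_S$ with no teardrops, which is of contact type over $[r_1,r_2]$ and near $\partial X$.

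The *Whitney brane* $S_b$ depends on $b\in\mathbb C$ if $N=1$. If $N=0$, we only allow $b=0$. It enters into curve counts as follows.

**(4.1)** Near a boundary component labeled by $S_b$, the almost complex structure on $X$ is $J_S$, and the inhomogeneous term vanishes on $X$. The boundary lifts to the sphere, except at finitely many *corners*. At a corner it jumps from the second disc to the first, in the direction of the boundary orientation. Corners move freely, and the perturbation data do not depend on them. Each corner has weight $b$.

In other words, we use $bx$ as a bounding cochain. For $N=0$, no corners occur.

**Lemma 4.1.** *Whitney branes can be added to the wrapped and relative Fukaya categories. The closed-open and open-closed maps, the split-generation criterion, properties (3.4)–(3.6), and Lemma 3.1 remain valid.*

*Proof.* All these statements come from zero- and one-dimensional moduli spaces of perturbed holomorphic curves. The hypotheses on the Lagrangian submanifolds are used to bound the energy, and to exclude disc bubbles disjoint from $D$. Fredholm theory and Gromov compactness with corners at a transverse double point are available from [AJ, AB, EES]. We check that the dimensions, finiteness properties and boundary strata are unchanged.

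A corner adds one parameter and lowers the index by $|x|=1$, so it does not change the dimension. Since $x$ then has even reduced degree, inserting it causes no additional signs. Each corner lowers the energy by $c$. Hence the number of corners is bounded once the limits and the intersection number with $D$ are fixed. Regularity is achieved as usual, by perturbations away from the boundary.

In a Gromov limit, the corners can be distributed over the stable components and Floer strips. Ordinary gluing accounts for this, and the weights multiply. The only new possibility is a tree of unperturbed discs attached along a boundary component labeled by $S_b$. A collision of corners would also produce such a tree.

The tree carries no marked points. As in the embedded case, it is therefore disjoint from $D$, and it lies in $X$ by the maximum principle. Take a disc at a tip of the tree. It has $k\geq0$ corners as in (4.1), and one attaching point, so its area is at most $(1-k)c$. If it is nonconstant, then $k=0$ and it is a teardrop, contrary to the choice of $J_S$. If it is constant, then $k\leq1$ and it is unstable. Hence there is no such tree. ∎

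For a small perturbation, $CF^*(S,S)$ has four generators, of degrees $0$, $n$, $2N-1$ and $n+1-2N$. If $N=0$, none has degree two, so the curvature of $S$ in $\mathcal F(M,D)$ vanishes.

**(4c) An exact triangle.** We now express $S_b$ in terms of the thimble.

**Proposition 4.2.** *In the derived wrapped category of $X$,*
$$S_b\cong\mathrm{Cone}\big(a_b:L[2N-2]\to L\big),$$
*where $a_b$ comes from $HF^{2-2N}(L^\sigma,L)$ for some $\sigma\in(1,2)$. If $N=1$, then $a_b=a_0\pm b\cdot\mathrm{id}$.*

*Proof.* By (3.2) and Lemma 4.1, the thimbles split-generate $S_b$. It is therefore enough to identify the module over the thimbles which it represents. We use the localisation description of the wrapped category [GPS1, GPS2].

For each thimble, choose a cofinal sequence of wrappings which are conical for $r\geq r_1$. We require their Legendrian boundaries to be pairwise disjoint, and to avoid $\phi_{[-\delta,0]}(\Lambda)$. This is possible for small $\delta$, since Reeb chords from $\Lambda_j$ to $\Lambda$ have only finitely many lengths modulo $1$. Include among them some $L^\sigma$ with $1<\sigma<2-\delta$. After perturbation, these test objects form a directed category $\mathcal O$, whose localisation at the continuation elements is the wrapped category of the thimbles. They are disjoint from the cap, and all their intersection points lie in $\{r<r_1\}$.

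Consider a polygon $u$ contributing to the $\mathcal O$-module $CF^*(\cdot,S_b)$. We use almost complex structures of contact type over $[r_1,r_2]$, and no inhomogeneous term. One boundary component of $u$ lies on $S$, and runs from the module input to the output. Let $k\geq0$ be its number of corners. Let $\nu$ be the signed number of times it crosses the cap from $L^{1-\delta}$ to $L$. Then
$$k+\nu=\begin{cases}1&\text{if it runs from }L^{1-\delta}\text{ to }L,\\ 0&\text{if it starts and ends on the same disc},\\ -1&\text{if it runs from }L\text{ to }L^{1-\delta}.\end{cases}\tag{4.2}$$

Take a regular level $\rho\in(r_1,r_2)$, and let $T=u^{-1}\{r\geq\rho\}$. Apply Stokes' theorem to $T$. The part of $\partial T$ at level $\rho$ contributes nonpositively, as in the integrated maximum principle [AS, Lemma 7.2]. The conical boundary conditions contribute zero. Hence
$$0\leq\int_Tu^*\omega\leq A\nu,$$
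where $A>0$ is the integral of $r\,ds$ across the cap. It follows that $\nu\geq0$, and that $u$ stays in $\{r\leq\rho\}$ if $\nu=0$.

The third case of (4.2) is therefore impossible. In the second case $k=\nu=0$, and $u$ is an ordinary polygon for $L$ or for $L^{1-\delta}$. Conversely, all such polygons stay in $\{r\leq\rho\}$, and so occur in this way. We obtain a short exact sequence of $\mathcal O$-modules
$$0\to CF^*(\cdot,L)\to CF^*(\cdot,S_b)\to CF^*(\cdot,L^{1-\delta})[2N-1]\to0.\tag{4.3}$$

Localisation turns its terms into the corresponding wrapped modules, and identifies $L^{1-\delta}$ with $L$. This gives the triangle. By the Yoneda lemma, $a_b$ is the image of the continuation element under the connecting map
$$HF^0(L^\sigma,L^{1-\delta})\longrightarrow HF^{2-2N}(L^\sigma,L).$$

That map counts strips in the first case of (4.2). Those with $(k,\nu)=(0,1)$ contribute a term independent of $b$. Those with $(k,\nu)=(1,0)$ have weight $b$, and are exactly the triangles defining the product with $x\in HF^0(L^{1-\delta},L)$. Since $x$ represents the identity, the last assertion follows. ∎

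**Corollary 4.3.** *If $N=0$, the cone of $w_L$ is split-generated by $S_0$. If $N=1$, then for each $\lambda\in\mathbb C$ there is a weight $b$ such that $S_b\cong\mathrm{Cone}(w_L-\lambda)$.*

*Proof.* Let $\kappa$ be the coefficient of $y$ in $a_0$.

If $N=0$, then $a_0=\kappa y$ by (3.1), and $w_L$ is a nonzero scalar times $y$ by Lemma 3.2. If $\kappa\neq0$, then $S_0$ is the cone of $w_L$. If $\kappa=0$, then $L$ is a summand of $S_0$, which also suffices.

If $N=1$, then $\kappa\neq0$. Otherwise $a_b$ would vanish for some $b$, making $L$ a summand of a closed brane, whereas $HW^0(L,L)$ is infinite-dimensional. As $b$ varies, $a_b$ runs through all classes of the form $\kappa y+\text{(scalar)}$. By Lemma 3.2, one of them is a nonzero multiple of $w_L-\lambda$. ∎

## 5. The closed manifold

**(5a) Extending the deformation.** Write $\mathcal C_q=\mathcal F(M,D)$, and let $\mathcal C$ be its reduction modulo $q$. We apply Section 2 to the wrapped algebra $R$ of the thimbles and the Borman-Sheridan class $w$. The hypotheses (2.3) follow from Section 3a and Corollary 4.3.

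Closed branes have finite-dimensional Floer cohomology with the thimbles, so $\mathcal C$ embeds into $\mathcal P$. By Corollary 4.3 and Lemma 2.1(i), this embedding is a Morita equivalence.

**Lemma 5.1.** *There is a deformation $\mathcal W_q$ which satisfies the assumptions of Proposition 2.2, and whose restriction to $\mathcal C$ is isomorphic to $\mathcal C_q$. If $N=1$, one can take the standard deformation, and $HH_*(\mathcal W_q)[q^{-1}]$ has rank $\dim H^*(M)$.*

*Proof.* Suppose that $N=0$. By Lemma 2.1(iii) and (2.1), $\mathcal C_q$ extends to a deformation $\mathcal W_q$ with the same Hochschild cohomology. Its first order class is $w$, by Lemma 3.1. Since $|q|=0$, the class $[D]$ is nilpotent in $QH^*(M)$ for degree reasons. By (3.4), $qz$ is nilpotent.

Suppose that $N=1$. By Lemma 3.1, $\mathcal C_q$ has the same first order class as the restriction of the standard deformation. The two are isomorphic by Lemma 2.1(iii) and (2.2). Applying (2.2) to $\mathcal W$ identifies the standard deformation with that in (3.3), which gives the rank. ∎

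**(5b) Proof of Theorem 1.1.** The categories $\mathcal C_q$ and $\mathcal P_q$ have the same Hochschild homology and Mukai pairing. By Proposition 2.2(iii) and (3.6), the map
$$OC:HH_*(\mathcal C_q)[q^{-1}]\longrightarrow QH^{*+n}(M)[q^{-1}]\tag{5.1}$$
is injective.

By Proposition 2.2(ii), torsion in Hochschild homology contributes only torsion to the cohomology of the dual complex. Hence (3.5) and the universal coefficient theorem give an injection
$$HH^*(\mathcal C_q)[q^{-1}]\hookrightarrow\big(HH_*(\mathcal C_q)[q^{-1}]\big)^\vee,\tag{5.2}$$
up to a shift. Its composition with $CO$ is the dual of (5.1).

We claim that (5.1) is surjective. If $N=1$, both sides have rank $\dim H^*(M)$, by Lemma 5.1 and Proposition 2.2(i).

If $N=0$, we have $HH^*(\mathcal C)\cong SH^*(X)$. Since the Morse-Bott spectral sequence has no terms in negative degrees, $HH^{-1}(\mathcal C)=0$ and the unit is nonzero. Therefore $q$ acts injectively on $HH^0(\mathcal C_q)$, and $CO(1)=1$ survives inverting $q$. By (5.2), some class $\beta$ has $OC(\beta)\neq0$ in degree $2n$. Choose a homogeneous $\beta'$ which pairs nontrivially with $\beta$. By (3.6), $OC(\beta')$ is a nonzero element of degree zero, hence invertible over $\mathbb C((q))$. The image of (5.1) is an ideal by (3.4), so it is everything.

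Thus (5.1) is an isomorphism in both cases. So is its dual, which is the composition of $CO$ with the injection (5.2). It follows that $CO$ is an isomorphism after inverting $q$. ∎

**(5c) Proof of Theorem 1.3.** We pass to strictly unital models, using normalized Hochschild complexes. Before split-closure, an object of $\mathcal F(M,D)_\lambda$ is a twisted complex over $\mathcal C$, together with a degree one correction to its differential, divisible by $q$, which makes the curvature equal to $\lambda q\cdot\mathrm{id}$.

Lemma 5.1 gives a functor from these objects to $\mathcal M_\lambda$. It is cohomologically full and faithful, since that holds modulo $q$. Solutions of the curvature equation can be transferred along isomorphisms modulo $q$. Hence its essential image contains every $(P,h)$ such that $P$ lies in the triangulated envelope of $\mathcal C$.

Because $\mathcal C$ split-generates $\mathcal P$, that envelope contains $P\oplus P[1]$ for every $P\in\mathcal P$ [Th]. The functor is therefore an equivalence after split-closure, and Lemma 2.3 proves (ii).

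By Corollary 4.3, the $R$-module $L_i\otimes_RK$ is isomorphic to a Whitney brane on $S_i$. Transfer the correction $q\epsilon$ to that brane. The direct sum of the resulting objects corresponds to $K$, whose endomorphism algebra is $F_\lambda$. This proves (i).

Finally, the generalized eigenvalues of $w$ decompose $\mathcal P$ into mutually orthogonal subcategories $\mathcal P_\lambda$. Correspondingly,
$$HH^*(\mathcal C_q)\cong\prod_\lambda HH^*(\mathcal P_{\lambda,q}).$$
The objects from (i) split-generate $\mathcal P_\lambda$ modulo $q$, and scalar curvature does not affect the normalized Hochschild complex. Hence the factor indexed by $\lambda$ is $HH^*(\mathcal F(M,D)_\lambda)$.

On that factor, $z-\lambda'$ is invertible for every $\lambda'\neq\lambda$. On the product of the other factors, $z-\lambda$ is invertible. Both statements can be checked modulo $q$. Since $CO(c_1(M))=qz$, Theorem 1.1 now gives (iii). ∎

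**Example 5.2.** Take $M=\mathbb CP^n$, with a pencil of degree $n+1$. By Theorem 1.3(i), the Floer cohomology of the Whitney branes is $q$-torsion for every $\lambda$. Nevertheless, their $A_\infty$-structure detects the eigenvalues of $c_1$. After inverting $q$, its Hochschild cohomology has rank one if $\lambda^{n+1}=(n+1)^{n+1}$, and is zero otherwise.
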